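\documentclass[12pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\cp}{\mathbb{CP}}
\newcommand{\rp}{\mathbb{RP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{Symplectic mapping classes of the quintic and cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X_d$ be a smooth hypersurface of degree $d\geq3$ in $\cp^4$. We ask which diffeomorphisms of $X_d$ are isotopic to symplectomorphisms. For the quintic, all orientation-preserving ones are. The same holds for every $d\geq5$ divisible by neither $3$ nor $4$, and it holds up to index at most $6$ for the other $d\geq5$. For the cubic it fails, although the almost complex structure gives no obstruction: every symplectomorphism preserves Beauville's quadratic form. As a result we determine, in every degree, the automorphisms of $H_3$ that come from symplectomorphisms and the primitive classes that contain Lagrangian spheres. The question about diffeomorphisms remains open for the quartic.

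Both halves of the proof track how a diffeomorphism changes the stable framing of a hypersurface. For $d\geq5$ we calculate this change for Dehn twists along explicit Lagrangian lens spaces and spheres, and find the coprime values $3$ and $8$. For $d=3$ we constrain it by applying a Rokhlin-type congruence to the pseudoholomorphic lines in a mapping torus.
\end{abstract}

\tableofcontents

\part{Introduction, definitions and constructions}

\section{Introduction}
Let $X_d\subset\cp^4$ be a smooth hypersurface of degree $d\geq3$, with the Fubini--Study form $\omega$. Parallel transport around a loop of smooth hypersurfaces gives a symplectomorphism of $X_d$, called a monodromy. Let $M_d$ and $G_d$ be the groups of smooth isotopy classes that contain, respectively, a monodromy and a symplectomorphism. Then
$$M_d\subset G_d\subset \MCG_d=\pi_0\mathrm{Diff}^+(X_d).$$
The largest group was described by Kreck and Su \cite{ks} and the smallest by Randal-Williams \cite{rw}. The index of $M_d$ in $\MCG_d$ is infinite \cite{hain}. This paper is about the group in the middle. We prove that $G_5=\MCG_5$, that nearly the same is true in all higher degrees, and that $G_3\neq\MCG_3$. Before stating the results precisely, we give three reasons to be interested in $G_d$.

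First, symplectomorphisms move Lagrangians around, and explicit Lagrangians in the quintic are scarce. Two standard sources are vanishing cycles and the real loci of the Fermat quintic. Alston \cite{alston} studied the Floer cohomology of the latter, and left open how the two families are related. We will see that the homology class of a real Lagrangian contains no vanishing cycle, but does contain a Lagrangian sphere. Spheres that are not vanishing cycles were asked for by Donaldson \cite{don}, and found by Greer \cite{greer} in rigid Calabi--Yau threefolds.

Next, Randal-Williams constructs a quadratic form $\mu$ on $\pi_3(X_d)$ that is preserved by $M_d$, and he poses four questions in \cite{rw}.
\begin{enumerate}
\item[(i)] Do all symplectomorphisms preserve $\mu$?
\item[(ii)] Is the distortion of the first Pontryagin class zero for symplectomorphisms?
\item[(iii)] Is $G_d=M_d$?
\item[(iv)] Is every symplectomorphism symplectically isotopic to a monodromy?
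\end{enumerate}
Our results answer all four negatively for every $d\geq5$, and answer (i) positively for $d=3$.

Finally, every element of $\MCG_d$ preserves $[\omega]$ and the homotopy class of the almost complex structure \cite[\S3.2]{rw}. So the usual topological obstructions to being symplectic are absent. So is Ruan's obstruction \cite{ruan}, since $\MCG_d$ fixes every curve class. Whether $G_d$ equals $\MCG_d$ is therefore a test of flexibility against rigidity, and both turn out to occur.

\section{Overview}
\subsection{The problem and summary of results}
Let $\Lambda=H_3(X_d;\zz)$, with its unimodular intersection form. For odd $d$, the form $\mu$ descends to a quadratic refinement $q:\Lambda\to\zz/2$ of the intersection form. Let $K_d\subset\MCG_d$ be the finite group of classes supported near an embedded $2$-sphere that generates $\pi_2(X_d)$. Let
$$\kappa(d)=\left\{\begin{array}{ll}2&4\mid d\\1&4\nmid d\end{array}\right\}\cdot\left\{\begin{array}{ll}3&3\mid d\\1&3\nmid d\end{array}\right\}.$$
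Section \ref{sec:framings} recalls a crossed homomorphism $v:\MCG_d\to\Lambda$ that vanishes on $M_d$.

\begin{theorem}\label{thm:flexible}
If $d\geq5$ then $\MCG_d=K_d\cdot G_d$, and the index of $G_d$ in $\MCG_d$ divides $\kappa(d)$. In particular, every orientation-preserving diffeomorphism of the quintic threefold is isotopic to a symplectomorphism.
\end{theorem}

\begin{theorem}\label{thm:rigid}
Let $f$ be a symplectomorphism of the cubic threefold. Then $v(f)\in4\Lambda$, and $f$ preserves $\mu$ and $q$. If $f$ acts trivially on $\Lambda$ then $v(f)\in8\Lambda$.
\end{theorem}

On diffeomorphisms of the cubic that act trivially on $\Lambda$, the invariant $v$ takes every value in $2\Lambda$. So most of these are not isotopic to symplectomorphisms; see Corollary \ref{cor:forms}. At the level of homology the answer is complete.

\begin{theorem}\label{thm:spheres}
Let $d\geq3$.
\begin{enumerate}
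\item The image of $G_d$ in $\Sp(\Lambda)$ is the whole group if $d\geq4$, and is the stabilizer of $q$ if $d=3$.
\item If $d\geq4$, every primitive class in $\Lambda$ contains an embedded Lagrangian sphere. If $d=3$, a primitive class $a$ contains one if and only if $q(a)=1$.
\item If $d\geq5$, every smoothly embedded $3$-sphere with primitive homology class is smoothly isotopic to a Lagrangian sphere.
\end{enumerate}
\end{theorem}

For even $d$, parts (1) and (2) already follow from Beauville's theorem on monodromy \cite{beau}.

\subsection{The method of attack}
By \cite{rw}, the invariant $v$ detects $M_d$ up to a group of order $\kappa(d)$. So the problem is to find the values of $v$ on symplectomorphisms. There are three ingredients:
\begin{enumerate}
\item a formula for $v$ on the Dehn twist along a Lagrangian $SU(2)/\Gamma$,
\item a supply of such Lagrangians, with control of their homology classes, and
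\item a congruence for $v$ that comes from the lines on a cubic.
\end{enumerate}
The twists in (1) are due to Seidel \cite{seidel}, and were studied for space forms by Mak and Wu \cite{mw}. Dimitroglou Rizell and Evans \cite{dre} used the dependence of a twist on a framing to produce non-algebraic symplectomorphisms of Milnor fibers. The Lagrangians in (2) are $SU(2)$-orbits, like Chiang's Lagrangian \cite{chiang,el}, but they are found in singular hypersurfaces. One of them is a Morse--Bott vanishing cycle of the kind considered in \cite{jerby}.

Ingredient (3) uses the tangent bundle of a moduli space and not only its fundamental class, an idea that appears in \cite{abou}. Other invariants of symplectomorphisms of threefolds are built from families of curves in \cite{blaier}. Smith and Ward \cite{sw} recently used the lines on a cubic to distinguish symplectic forms on $S^2\times X_3$. No virtual techniques are needed here.

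\subsection{Organization}
Part I ends with the results on smooth mapping classes that we quote. Part II develops the three ingredients. Part III applies them degree by degree, returns to the real Lagrangians, and lists what is left undone.

\subsection{Conventions and notation}
\begin{itemize}
\item $X=X_d$, and $x\in H^2(X;\zz)$ is the hyperplane class. (Co)homology is integral unless stated otherwise.
\item $\Lambda$ is identified with $H^3(X)$ by Poincar\'e duality. It is the only odd cohomology of $X$.
\item $\II_d\subset\MCG_d$ is the subgroup acting trivially on $\Lambda$, and hence on all of $H^*(X)$.
\item A homology class is primitive if some integral cohomology class takes the value $1$ on it.
\item Smooth hypersurfaces of the same degree are identified by symplectic parallel transport.
\item By Moser's theorem, $G_d$ does not change if $\omega$ is replaced by a cohomologous K\"ahler form. We make such replacements freely.
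\end{itemize}
We use two facts from Lefschetz theory \cite{lam}: the classes of vanishing cycles generate $\Lambda$, and up to sign they form one $M_d$-orbit. In particular they are primitive.

\section{Framings and mapping classes}\label{sec:framings}
Let $V=\cc^5$ and $X=\{F=0\}\subset\mathbb P(V)$. Splitting the Euler sequence and the sequence
$$0\to TX\to T\cp^4|_X\xrightarrow{dF}\OO(d)\to0$$
gives an isomorphism, unique up to homotopy,
$$\theta_F:\cc\oplus TX\oplus\OO(d)\to\OO(1)\otimes V.$$
For an arbitrary form $F$, this makes sense on the part of $\{F=0\}$ where $dF\neq0$, and it varies continuously with $F$. In an affine chart it is a stabilization of the isomorphism $TX\oplus\cc\cong\cc^4$ given by the affine equation.

A \emph{framing} of $X$ is a homotopy class of oriented stable isomorphisms between the real bundles underlying the two sides of $\theta_F$. Framings form a torsor over $[X,SO]\cong H^3(X;\pi_3SO)=\Lambda$. An orientation-preserving diffeomorphism $f$ fixes $x$. The isomorphism $f^*\OO(1)\cong\OO(1)$ is unique up to homotopy because $H^1(X)=0$. So $f$ acts on framings, and we define
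$$v(f)=f^*\theta_F-\theta_F\in\Lambda.$$
This is the invariant $\delta^{\mathrm{hyp}}$ of \cite{rw}. It satisfies
\begin{equation}\label{eq:cocycle}
v(fg)=g^*v(f)+v(g).
\end{equation}
Since $\theta_F$ varies continuously with $F$, it is preserved by parallel transport, and $v$ vanishes on $M_d$.

Recall that $\pi_3(X)$ is an extension of $\Lambda$ by $\zz/d$, and that $\MCG_d$ acts trivially on the subgroup $\zz/d$. The next theorem collects what we need from Beauville, Kreck--Su and Randal-Williams. All of it can be found in \cite[Theorem A and \S\S2.2, 2.3, 3]{rw}.

\begin{theorem}\label{thm:quoted}
Let $d\geq3$.
\begin{enumerate}
\item[(a)] The image of $M_d$ in $\Sp(\Lambda)$ is the whole group if $d$ is even, and the stabilizer of $q$ if $d$ is odd.
\item[(b)] $K_d$ is normal in $\MCG_d$ and acts trivially on $\pi_3(X)$, and $K_d\cap M_d$ has index $\kappa(d)$ in $K_d$.
\item[(c)] $v^{-1}(0)=K_d\cdot M_d$. This group preserves $\mu$, but $\MCG_d$ does not.
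\item[(d)] $v$ maps the subgroup acting trivially on $\pi_3(X)$ onto $2\Lambda$.
\item[(e)] Let $f\in\II_d$ have mapping torus $Y$, and let $\epsilon\in H^1(Y)$ be the generator pulled back from the circle. Then $p_1(Y)-(5-d^2)x^2=\pm2\epsilon\, v(f)$.
\end{enumerate}
\end{theorem}

By (\ref{eq:cocycle}), $v$ is a homomorphism on $\II_d$, and $v(g^{-1}fg)=g^*v(f)$ for $f\in\II_d$. Hence
$$B_d=v(G_d\cap\II_d)$$
is a $G_d$-invariant subgroup of $\Lambda$.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item If $d$ is odd then $v(\II_d)=2\Lambda$.
\item $2v(g)\in B_d$ for every $g\in G_d$.
\item If $a$ is primitive and $ka\in B_d$, then $k\Lambda\subset B_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $f\in\II_d$ then $f^d$ acts trivially on $\pi_3(X)$. So $d\,v(f)\in2\Lambda$ by Theorem \ref{thm:quoted}(d), and $v(f)\in2\Lambda$. The reverse inclusion is also (d).

(2) By Theorem \ref{thm:quoted}(a), some $m\in M_d$ acts on $\Lambda$ as $-1$. Then $mg=gmt$ with $t\in G_d\cap\II_d$. Applying $v$ gives $v(g)=-v(g)+v(t)$.

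(3) Let $\alpha$ be the class of a vanishing cycle. By the Picard--Lefschetz formula, $B_d$ contains $k(\alpha\cdot a)\alpha$. By invariance it contains $k(\alpha\cdot a)\alpha'$ for every other vanishing cycle $\alpha'$. Vanishing cycles generate $\Lambda$, so the integers $\alpha\cdot a$ have no common factor. Therefore $k\Lambda\subset B_d$.
\end{proof}

\part{Properties of Lagrangians and lines}

\section{Dehn twists along space forms}
By a \emph{space form} in $X$ we mean a Lagrangian embedding of $L=SU(2)/\Gamma$, where $\Gamma\subset SU(2)$ is finite and acts on the right. The model Dehn twist $\tilde\tau$ of $T^*S^3$ commutes with $SO(4)$, so it descends to a compactly supported symplectomorphism of $T^*L$. Inserting this into a Weinstein neighborhood gives the Dehn twist $\tau_L\in G_d$. It acts on $\Lambda$ by
\begin{equation}\label{eq:PL}
a\mapsto a\pm|\Gamma|\,(a\cdot[L])\,[L].
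\end{equation}

\subsection{The defect}
Pull $\theta_F$ back along $SU(2)\to L\subset X$. The bundle $TX$ becomes $TSU(2)\otimes\cc$, which we trivialize by left translation. The bundle $\OO(1)$ becomes trivial, in a way that is unique up to homotopy. So $\theta_F$ becomes a map $SU(2)\to GL_5(\cc)$. Let $n(L)\in\pi_3(U)=\zz$ be its class, where the inclusion of $SU(2)$ has class $1$.

\begin{definition}
The \emph{defect} of $L$ is $\delta(L)=n(L)-2$.
\end{definition}

A representation $W$ of $SU(2)$ with weights $w_i$ defines a class in $\pi_3(U)$. Computing $\ch_2$ of the associated bundle on $S^4$ shows that this class is $\ind W=\frac12\sum w_i^2$. Thus
$$\ind\cc=0,\qquad\ind\cc^2=1,\qquad\ind\Sym^2\cc^2=4,\qquad\ind\Sym^3\cc^2=10.$$

\begin{lemma}\label{lem:index}
\begin{enumerate}
\item Let $SU(2)$ act linearly on $V$ and preserve $F$. Let $L\subset\{F=0\}$ be a Lagrangian orbit along which $dF\neq0$. Then $n(L)=\ind V$.
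\item Let $SU(2)$ act linearly on $W=\cc^{k+3}$ and preserve functions $f_1,\dots,f_k$. Let $L$ be a totally real $3$-dimensional orbit in their common zero set $Z$, along which the $df_i$ are independent. Then the resulting isomorphism $TZ\oplus\cc^k\cong W$ along $L$ has class $\ind W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use invariant metrics for the splittings, and in (1) use the group action to trivialize $\OO(1)$ over $SU(2)$. The isomorphism in question is then equivariant, and its source is trivialized by the action. So its value at $g\in SU(2)$ is its value at $1$ followed by the action of $g$.
\end{proof}

\subsection{The formula for a twist}
\begin{prop}\label{prop:twist}
If $L$ is a space form in $X$ then $v(\tau_L)=\pm\delta(L)[L]$.
\end{prop}
\begin{proof}
Let $N$ be a Weinstein neighborhood containing the support of $\tau_L$, and let $\tilde N\subset T^*S^3$ be its universal cover. Since $H^2(N)$ is torsion, $\OO(1)|_N=\tilde N\times_\Gamma\cc$ for some character of $\Gamma$. The map $\tilde\tau\times\mathrm{id}$ lifts $\tau_L$ to $\OO(1)|_N$, and this lift extends by the identity over the rest of $X$.

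With this lift, $\tau_L^*\theta_F$ and $\theta_F$ are equal outside $N$. Their difference is therefore a class in $H^3(N,\partial N)=\zz$. So $v(\tau_L)=c[L]$, where $c$ is the value of this class on a cotangent disc $D$. The disc lifts to $\tilde N$. Hence $c$ depends only on $\tilde\tau$ and on the homotopy class of the stable trivialization of $T\tilde N$ pulled back from $\theta_F$. Since $\pi_3(U)\to\pi_3(SO)$ is an isomorphism, this homotopy class is measured by $n=n(L)$. Thus $c=c(n)$ is a universal function, independent of $\Gamma$ and $X$.

Multiply the trivialization by a map $\gamma:\tilde N\to SO$ of class $k\in\pi_3(SO)$. The difference class on $D$ changes by the class of $(\gamma\circ\tilde\tau)\gamma^{-1}$, which is the value of $\gamma$ on the closed cycle $\tilde\tau(D)-D$. Up to sign, this cycle is homologous to the zero section. So $c(n)=\pm(n-n_0)$ for a constant $n_0$.

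To find $n_0$, regard an affine chart as the space of $2\times2$ matrices $z$. Take a hypersurface whose only singularity is a node with equation $\det z+O(|z|^3)=0$, and smooth it by adding a small constant. After rescaling, the vanishing cycle $L$ converges to $SU(2)\subset\{\det z=1\}$. This is an orbit in $\cc^2\oplus\cc^2$, so $n(L)=2$ by Lemma \ref{lem:index}(2). The twist $\tau_L$ is a monodromy and $[L]\neq0$, so $c(2)=0$. Hence $n_0=2$.
\end{proof}

\section{Lagrangians from singular hypersurfaces}
Let $F_0$ be a form of degree $d$, possibly reducible or non-reduced. Fix a K\"ahler form on $\cp^4$ cohomologous to $\omega$. Let $L\subset\{F_0=0\}$ be a space form along which $dF_0\neq0$.

Choose $F_1$ defining a smooth hypersurface. For small $s\neq0$, the hypersurface $X=\{F_0+sF_1=0\}$ is smooth. The family is a submersion near $L$, so symplectic parallel transport carries $L$ to a nearby space form in $X$. By continuity this has the same defect. We also call it $L$.

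\subsection{Primitivity}
\begin{lemma}\label{lem:primitive}
Suppose $F_0=F'F''$ with $F''$ non-constant. Let $A=\{F''\neq0\}$ and $Z=A\cap\{F'=0\}$, and suppose $dF'\neq0$ on $Z$. If $L\subset Z$ and $[L]$ is primitive in $H_3(Z)$, then $[L]$ is primitive in $H_3(X)$ for small $s\neq0$.
\end{lemma}
\begin{proof}
Let $W_0=\{F_0\neq0\}=A\setminus Z$ and $W=\cp^4\setminus X$. Let $D\to L$ be a small disc bundle normal to $Z$.

Since $A$ is a smooth affine fourfold, $H_5(A)=0$ and $H_4(A)$ is free \cite{af}. So in the Gysin sequence
$$H_5(A)\to H_3(Z)\to H_4(W_0)\to H_4(A)$$
the middle map is split injective. It sends $[L]$ to $[\partial D]$, which is therefore primitive in $H_4(W_0)$.

Let $h_s=|F_0+sF_1|^2/|z|^{2d}$, a real algebraic function on $\cp^4$. Choose $\eta>0$ smaller than the positive critical values of $h_0$, and smaller than its values on $\partial D$. Then $C_0=\{h_0\geq\eta\}$ is a deformation retract of $W_0$. For small $s$, the set $C_s=\{h_s\geq\eta\}$ is isotopic to $C_0$ by an isotopy fixing $\partial D$.

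The function $-\log h_s$ is a strictly plurisubharmonic exhaustion of $W$, and $C_s$ is a regular sublevel set. So $W$ is obtained from $C_s$ by attaching cells of dimension at most $4$. Hence $H_4(C_s)\to H_4(W)$ is split injective, and $[\partial D]$ is primitive in $H_4(W)$.

Finally, for small $s$, the disc bundle $D$ meets $X$ transversally in a cycle homologous to $L$. So $[\partial D]$ is the image of $[L]$ under the homomorphism $H_3(X)\cong H_5(\cp^4,W)\to H_4(W)$. A class with primitive image is primitive.
\end{proof}

\subsection{Three examples}
Representations of $SU(2)$ are given invariant Hermitian metrics. The orbit of $[w]\in\mathbb P(V)$ is isotropic if the moment map vanishes there, that is, if $\langle\xi w,w\rangle=0$ for all $\xi\in\mathfrak{sl}_2$. For a binary quadratic form $p=p_0u_1^2+2p_1u_1u_2+p_2u_2^2$, let $Q(p)=p_0p_2-p_1^2$.

\begin{prop}\label{prop:examples}
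For every $d\geq5$, $X_d$ contains space forms of defect $3$ and of defect $8$. Both have primitive homology classes and fundamental groups of odd order.
\end{prop}
\begin{proof}
\emph{Defect $8$.} Let $V$ be the space of pairs $(z_0,c)$, where $z_0\in\cc$ and $c$ is a binary cubic. Let $\Delta$ be the discriminant, normalized so that $\Delta(u_1^3+u_2^3)=1$. Set
$$F_0=(\Delta(c)-z_0^4)\cdot z_0^{d-4}.$$
Then $Z=\{\Delta=1\}\subset\cc^4$ is smooth.

A cubic with distinct roots has the form $\ell_1^3+\ell_2^3$. The linear forms $\ell_i$ are unique up to order and cube roots of unity, and $\Delta=\det(\ell_1,\ell_2)^6$. It follows that $Z\cong SL_2(\cc)/\zz_3$ is the orbit of $w=(1,u_1^3+u_2^3)$, with diagonal stabilizer.

The weights occurring in $w$ are $0$ and $\pm3$, and the last two have equal norm. No two of these weights differ by $2$, so the moment map vanishes at $[w]$. The $SU(2)$-orbit $L=SU(2)/\zz_3$ is therefore Lagrangian. By the polar decomposition it is a deformation retract of $Z$, so Lemma \ref{lem:primitive} applies. By Lemma \ref{lem:index}, $\delta(L)=10-2=8$.

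\medskip
\emph{Defect $3$, for $d=5$.} Let $V$ be the space of pairs $(p,y)$, where $p$ is a binary quadratic form and $y\in\cc^2$. Use the norm $|p_0|^2+2|p_1|^2+|p_2|^2+|y|^2$. Set
$$F_0=Q(p)\cdot p(y),\qquad Z=\{Q(p)=0,\ p(y)\neq0\},\qquad w=\bigl(u_1^2,(\sqrt2,0)\bigr).$$
Note that $dQ\neq0$ on $Z$, since $p\neq0$ there.

A point of $Z$ can be scaled so that $p(y)=2$, uniquely up to a cube root of unity. An element of $SL_2(\cc)$ moves $y$ to $(\sqrt2,0)$, and then $p_0=1$. A unique element of the stabilizer of $y$ makes $p_1=0$, and then $p_2=0$. So $Z\cong SL_2(\cc)/\zz_3$ is the orbit of $[w]$, again with diagonal stabilizer.

The vector $w$ has a component of weight $-2$ and squared norm $1$, and a component of weight $1$ and squared norm $2$. So the moment map vanishes at $[w]$. As before, the $SU(2)$-orbit $L$ is a Lagrangian lens space and a deformation retract of $Z$. Its defect is $4+1-2=3$.

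\medskip
\emph{Defect $3$, for $d\geq6$.} Let $\cc^6$ be the space of triples $(p,t,y)$, with $p$ and $y$ as above and $t\in\cc$ invariant. For $r\in\cc$ let
$$Z_r=\{Q(p)-1=ry_1,\quad t=ry_2,\quad p(y)=1\}\subset\cc^6.$$
The three equations are transverse along $Z_0$. The normal form argument above shows that $SL_2(\cc)$ acts simply transitively on $Z_0$.

The function
$$\rho=\tfrac12\log\bigl((1+|p|^2+|t|^2)^2+|y|^2\bigr)$$
is an $SU(2)$-invariant K\"ahler potential on $\cc^6$, and it is exhausting. Let $L_0\cong SU(2)$ be an orbit on which $\rho|_{Z_0}$ attains its minimum. The form $d^c(\rho|_{Z_0})$ vanishes at each point of $L_0$, so $L_0$ is Lagrangian. Parallel transport gives a Lagrangian sphere $L\subset Z_r$ for small $r\neq0$.

Eliminating $y$ identifies $Z_r$ with the affine quintic
$$Z=\bigl\{p\bigl(Q(p)-1,\,t\bigr)=r^2\bigr\}\subset\cc^4.$$
We choose $r$ so that $r^2$ is a regular value. In homogeneous coordinates $z=(z_0,p,t)$, the potential $\rho$ becomes
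$$\tfrac12\log\bigl(|z|^4+|r|^{-2}|Q(p)-z_0^2|^2+|r|^{-2}|z_0t|^2\bigr).$$
This defines a K\"ahler form on $\cp^4$ cohomologous to $\omega$. Let $F'$ be the homogenized quintic, and let $F_0=F'\cdot z_0^{d-5}$.

The map $y:Z\to\cc^2\setminus\{0\}$ has degree $\pm1$ on $L$, because on $L_0$ it is an orbit map. So $[L]$ is primitive in $H_3(Z)$, and Lemma \ref{lem:primitive} applies.

The first two equations of $Z_r$ cut out a copy of $\cc^4$, which is contractible. Hence the trivialization of $TZ$ given by all three equations is stably homotopic to the one given by the quintic equation in $\cc^4$. Letting $r\to0$ and using Lemma \ref{lem:index}(2) gives $n(L)=4+0+1$. So $\delta(L)=3$.
\end{proof}

\section{Lines in a family of cubics}\label{sec:lines}
In this section $X$ is the cubic, so $c_1(X)=2x$ and $x^3=3$. Let $f$ be a symplectomorphism acting trivially on $\Lambda$, and let $Y$ be its mapping torus. The goal is to prove

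\begin{prop}\label{prop:lines}
$v(f)\in8\Lambda$.
\end{prop}

\subsection{The mapping torus}
By the Wang sequence, $H^k(Y)$ is an extension of $H^k(X)$ by $\epsilon H^{k-1}(X)$. In particular $x$ and $\OO(1)$ extend uniquely to $Y$, and $H^2(Y;\zz/2)=\{0,x\}$.

Since $H^5(Y;\qq)=\qq\,\epsilon x^2$, each $b\in\Lambda$ has a unique lift $\bar b\in H^3(Y;\qq)$ with
$$x\bar b=0.$$
It is obtained from an integral lift by adding a multiple of $\frac13\epsilon x$, so $3\bar b$ is integral. Since $H^6(Y)=H^6(X)$, we also have
\begin{equation}\label{eq:product}
\bar a\,\bar b=\tfrac13(a\cdot b)\,x^3.
\end{equation}

Choose a fiberwise almost complex structure $J$ on $Y$ compatible with $\omega$. This is possible because $f$ is symplectic. It makes the vertical tangent bundle $T$ complex. In $K^0(Y)$ write
$$T=E+\nu,\qquad E=5\OO(1)-\OO(3)-1.$$
The class $\nu$ vanishes on the fiber, so it comes from $K^{-1}(X)$. The Chern character identifies this group with $\Lambda$. Since $p_1=2\ch_2$, Theorem \ref{thm:quoted}(e) gives
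$$\ch(\nu)=\epsilon\bar v,\qquad v=\pm v(f).$$
By Lemma \ref{lem:algebra}(1), $v\in2\Lambda$. So $\nu$ is divisible by $2$ in $K^0(Y)$.

\subsection{The moduli space}
Let $S$ be the space of unparametrized $J$-holomorphic spheres of degree $1$ in the fibers of $Y$. These have the least possible area, so they are simple and cannot bubble. For generic $J$, the space $S$ is therefore a closed oriented manifold \cite[Chapters 3 and 5]{ms}. Its dimension is $5$. Let
$$\pi:P\to S,\qquad e:P\to Y$$
be the universal curve and the evaluation map. Both $P$ and $Y$ have dimension $7$. The degree of $e$ is the Gromov--Witten count of lines through a point. This is $6$, because a general point of a cubic threefold lies on six lines, each with trivial normal bundle \cite{cg}.

Write $\pi_!$ for the index of the fiberwise $\bar\partial$ operator, and $T_\pi$ for the tangent bundle of the fibers of $\pi$. The bundle $e^*\OO(1)$ has degree $1$ on these fibers. So $R=\pi_!e^*\OO(1)$ has rank $2$, and $P$ is the projective bundle of lines in $R^*$. Put $h=e^*x$ and $\sigma_i=c_i(R)$, and omit $\pi^*$ from the notation for cohomology classes. Then
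$$h^2=\sigma_1h-\sigma_2,\qquad\pi_*h=1,\qquad c_1(T_\pi)=2h-\sigma_1,$$
$$\pi_!e^*\OO(3)=\Sym^3R,\qquad\pi_!T_\pi=\mathrm{End}(R)-1.$$

The tangent space of $S$ is the kernel of the parametrized linearized operator, modulo infinitesimal reparametrizations. On each curve the linearized operator differs from a complex linear Cauchy--Riemann operator by a term of order zero. Hence $TS$ is stably the real bundle underlying $\pi_!e^*T-\pi_!T_\pi$. So the virtual bundle $\xi=TP-e^*TY$ underlies $\xi_0+\xi_1$, where
$$\xi_0=T_\pi+\pi^*(\pi_!e^*E-\pi_!T_\pi)-e^*E,\qquad\xi_1=\pi^*\pi_!e^*\nu-e^*\nu.$$

\begin{lemma}\label{lem:rokhlin}
For every $b\in\Lambda$, the number $\int_Pp_1(\xi)\,e^*(3\bar b)$ is divisible by $48$.
\end{lemma}
\begin{proof}
We have
$$c_1(\xi_0)=(2h-\sigma_1)+(5\sigma_1-6\sigma_1)-2h=-2\sigma_1,$$
and $\xi_1$ is divisible by $2$. So $w_2(\xi)=0$.

The Riemann--Roch theorem of Atiyah and Hirzebruch \cite{ah} applies to a map $e$ of closed oriented manifolds of equal dimension with $w_2(\xi)=0$. It gives a class $\beta\in KO(Y)$ with $\ch(\beta\otimes\cc)=e_*\hat A(\xi)$. In degree $4$ this says
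$$p_1(\beta)=-\tfrac1{24}\,e_*p_1(\xi).$$
Modulo $2$ we have $p_1(\beta)=w_2(\beta)^2$, which is $0$ or $x^2$. Since $\int_Yx^2\cdot3\bar b=0$, the integer $\int_Yp_1(\beta)\cdot3\bar b$ is even.
\end{proof}

\subsection{Calculation of the integral}
We now use rational coefficients. For $b\in\Lambda$ let $\hat b=\pi_*e^*\bar b\in H^1(S;\qq)$.

\begin{lemma}\label{lem:vanish}
$e^*\bar b=(h-\sigma_1)\hat b$, and $\sigma_2\hat b=\sigma_1^2\hat b=0$.
\end{lemma}
\begin{proof}
Write $e^*\bar b=h\hat b+b'$ with $b'\in H^3(S;\qq)$. Then
$$0=h\,e^*\bar b=(\sigma_1\hat b+b')h-\sigma_2\hat b.$$
So $b'=-\sigma_1\hat b$ and $\sigma_2\hat b=0$.

Next, $\pi_*(h-\sigma_1)^2=-\sigma_1$, so for any $a\in\Lambda$
\begin{equation}\label{eq:push}
\pi_*e^*(\bar a\,\bar b)=-\sigma_1\hat a\hat b.
\end{equation}
Also $\pi_*h^3=\sigma_1^2-\sigma_2$. Hence (\ref{eq:product}) gives
$$-\sigma_1\hat a\hat b=\tfrac13(a\cdot b)(\sigma_1^2-\sigma_2).$$
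Multiply by $\hat b$ and use $\hat b^2=0$ and $\sigma_2\hat b=0$. This gives $(a\cdot b)\,\sigma_1^2\hat b=0$. If $b\neq0$, we can choose $a$ with $a\cdot b\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lines}]
The class $p_1(\xi_0)$ is a linear combination of $h^2$, $h\sigma_1$, $\sigma_1^2$ and $\sigma_2$. Each of these annihilates $e^*\bar b$, by Lemma \ref{lem:vanish} and the relation $x\bar b=0$. So only $\xi_1$ contributes to the integral.

The index theorem for families \cite{as} gives
$$\ch_2(\pi_!e^*\nu)=\tfrac12\pi_*\bigl((2h-\sigma_1)\,\epsilon\,e^*\bar v\bigr)=-\tfrac12\epsilon\sigma_1\hat v.$$
Therefore $p_1(\xi_1)=-\epsilon\sigma_1\hat v-2\epsilon\,e^*\bar v$. Let
$$I=\int_P\epsilon\,e^*(\bar v\,\bar b).$$
Since $e$ has degree $6$, we have $I=\pm6(v\cdot b)$. By (\ref{eq:push}), $I=-\int_S\epsilon\sigma_1\hat v\hat b$. Hence
$$\int_Pp_1(\xi)\,e^*\bar b=-\int_S\epsilon\sigma_1\hat v\hat b-2I=-I.$$
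Lemma \ref{lem:rokhlin} now says that $48$ divides $18(v\cdot b)$. So $8$ divides $v\cdot b$ for every $b\in\Lambda$, and $v\in8\Lambda$ by unimodularity.
\end{proof}

\part{Calculations of symplectic mapping classes}

\section{Case (1): $d\geq5$}
Let $L$ and $L'$ be the space forms of defect $3$ and $8$ given by Proposition \ref{prop:examples}.

\begin{lemma}\label{lem:big}
$B_d=v(\II_d)$, and $G_d\to\Sp(\Lambda)$ is surjective.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:twist} and Lemma \ref{lem:algebra}(2), $B_d$ contains $6[L]$ and $16[L']$. Both $[L]$ and $[L']$ are primitive. So by Lemma \ref{lem:algebra}(3),
$$B_d\supset6\Lambda+16\Lambda=2\Lambda.$$

Suppose $d$ is even. Then $M_d$ already surjects onto $\Sp(\Lambda)$. Choose $m\in M_d$ with $m\tau_L\in\II_d$. Then $v(m\tau_L)=\pm3[L]$, so $B_d\supset3\Lambda$. Hence $B_d=\Lambda$.

Suppose $d$ is odd. Then $B_d=2\Lambda=v(\II_d)$ by Lemma \ref{lem:algebra}(1). If $\tau_L$ preserved $q$, we could again choose $m$ with $m\tau_L\in\II_d$. This would give $3[L]\in2\Lambda$, which is false. So $\tau_L$ does not preserve $q$.

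By (\ref{eq:PL}), $\tau_L$ acts on $\Lambda/2\Lambda$ as the transvection along $[L]$. The transvection along a non-zero vector $a$ preserves $q$ exactly when $q(a)=1$. So $q([L])=0$.

The image of $M_d$ in $\Sp(\Lambda/2\Lambda)$ is the orthogonal group of $q$. It contains the transvections with $q(a)=1$, and by Witt's theorem it is transitive on the non-zero vectors with $q(a)=0$. Thus the image of $G_d$ contains all transvections, and these generate $\Sp(\Lambda/2\Lambda)$. The image of $M_d$ in $\Sp(\Lambda)$ also contains the level $2$ congruence subgroup. So $G_d$ surjects onto $\Sp(\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flexible}]
Let $\phi\in\MCG_d$. By Lemma \ref{lem:big} there is $g_1\in G_d$ with $\phi g_1\in\II_d$. By the same lemma there is $g_2\in G_d\cap\II_d$ with $v(\phi g_1g_2)=0$. By Theorem \ref{thm:quoted}(c), $\phi g_1g_2\in K_d\cdot M_d$. Hence $\phi\in K_d\cdot G_d$.

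The index of $G_d$ in $\MCG_d$ is then the index of $K_d\cap G_d$ in $K_d$. This divides $\kappa(d)$ by Theorem \ref{thm:quoted}(b). Finally, $\kappa(5)=1$.
\end{proof}

Since $K_d$ acts trivially on $\pi_3(X)$ and $\MCG_d$ does not preserve $\mu$, neither does $G_d$. By Theorem \ref{thm:quoted}(e), the distortion of $p_1$ is $\pm2v$, which is not identically zero on $G_d\cap\II_d$. This answers questions (i) and (ii) of the introduction negatively, and hence also (iii) and (iv).

\section{Case (2): $d=3$}
\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Proposition \ref{prop:lines} says that $B_3\subset8\Lambda$. For any $f\in G_3$, Lemma \ref{lem:algebra}(2) gives $2v(f)\in8\Lambda$, so $v(f)\in4\Lambda$.

By Theorem \ref{thm:quoted}(d), there is a mapping class $\psi$ acting trivially on $\pi_3(X)$ with $v(\psi)=-v(f)$. Then $v(f\psi)=0$, so $f\psi$ preserves $\mu$ by Theorem \ref{thm:quoted}(c). Hence $f$ preserves $\mu$, and therefore $q$.
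\end{proof}

\begin{corollary}\label{cor:forms}
The cubic threefold carries $4^{10}$ cohomologous symplectic forms that are homotopic through non-degenerate $2$-forms, and no two of which are joined by a path of symplectic forms.
\end{corollary}
\begin{proof}
Here $\Lambda$ has rank $10$. Choose elements $\phi\in\II_3$ whose values $v(\phi)$ represent the $4^{10}$ cosets of $8\Lambda$ in $2\Lambda$, and take the forms $\phi^*\omega$. These are homotopic through non-degenerate forms, because $\MCG_3$ preserves the homotopy class of the almost complex structure \cite[\S3.2]{rw}.

Suppose a path of symplectic forms joins $\phi^*\omega$ to $\phi'^*\omega$. Since $b_2=1$, it can be rescaled to have constant cohomology class. By Moser's theorem $\phi'\phi^{-1}\in G_3$. So $v(\phi')-v(\phi)\in8\Lambda$, and $\phi=\phi'$.
\end{proof}

\section{Lagrangian spheres and real Lagrangians}
\begin{proof}[Proof of Theorem \ref{thm:spheres}]
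(1) Combine Lemma \ref{lem:big} for $d\geq5$, Theorem \ref{thm:quoted}(a) for $d=4$, and Theorems \ref{thm:rigid} and \ref{thm:quoted}(a) for $d=3$.

(2) The group $\Sp(\Lambda)$ is transitive on primitive vectors. So for $d\geq4$, every primitive class contains the image of a vanishing cycle under a symplectomorphism.

Let $d=3$. The twist along a Lagrangian sphere of primitive class $a$ preserves $q$ by Theorem \ref{thm:rigid}, so $q(a)=1$. Conversely, the stabilizer of $q$ is transitive on primitive vectors with $q=1$. This follows from Witt's theorem, together with the transitivity of the level $2$ subgroup on primitive vectors with a given reduction mod $2$. So each such class contains a vanishing cycle.

(3) Let $\Sigma$ be an embedded sphere with primitive class. The Hurewicz map is onto in degree $3$. So by the Whitney trick, there is an embedded sphere meeting $\Sigma$ transversally in one point. Both normal bundles are trivial, since $\pi_2(SO(3))=0$. Hence $X=X'\#(S^3\times S^3)$ as oriented manifolds, with $\Sigma=S^3\times\{pt\}$.

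The oriented diffeomorphism type of $X'$ does not depend on $\Sigma$. Indeed, by Wall \cite{wall} and Jupp \cite{jupp} it is determined by $b_3$, the cubic form, $w_2$ and $p_1$. So some $\phi\in\mathrm{Diff}^+(X)$ takes a vanishing cycle $\Sigma_0$ to $\Sigma$.

By Theorem \ref{thm:flexible}, $\phi$ is isotopic to $kg$, where $g$ is a symplectomorphism and $k$ is supported near a $2$-sphere. By general position we may take the support of $k$ to miss $g(\Sigma_0)$. Then $\Sigma$ is isotopic to the Lagrangian sphere $g(\Sigma_0)$.
\end{proof}

We can now compare the real Lagrangians of \cite{alston} with vanishing cycles. Let $X$ be the Fermat quintic $\{\sum z_i^5=0\}$, and let $L\cong\rp^3$ be its real locus. Let $g_i$ multiply $z_i$ by $e^{2\pi\sqrt{-1}/5}$. The real Lagrangians are the images of $L$ under the group generated by the $g_i$. Each $g_i$ is a monodromy, because $U(5)$ is connected. So it is enough to consider $L$.

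\begin{prop}
The class $[L]$ contains no vanishing cycle, but it contains an embedded Lagrangian sphere. The twist $\tau_L$ is smoothly isotopic to a monodromy.
\end{prop}
\begin{proof}
By \cite{alston}, $L$ meets $g_1g_2^2g_3^3L$ transversally in one point. So $[L]$ is primitive, and it contains a Lagrangian sphere by Theorem \ref{thm:spheres}.

Also by \cite{alston}, any two of the five Lagrangians $g_1^jL$ meet cleanly in a copy of $\rp^2$. Since $\chi(\rp^2)=1$, all ten intersection numbers are odd. The sum of the five classes is $g_1$-invariant and $X/\langle g_1\rangle=\cp^3$, so the sum is zero. Applying $q$ gives $0=5q([L])+10$ in $\zz/2$. Thus $q([L])=0$, whereas vanishing cycles have $q=1$.

For the last statement, let $\mathbf 1=(1,\dots,1)$ and $F=\sum z_i^5$. Then $dF(\mathbf 1)>0$ on $\rr^5\setminus\{0\}$. So projection along $\mathbf 1$ is a diffeomorphism from the punctured real cone over $L$ to $\rr^4\setminus\{0\}$. Use $\mathbf 1$ to split $dF$. On the double cover of $L$, the framing $\theta_F$ is then stably the complexification of the framing of the unit sphere $SU(2)\subset\rr^4$. As a representation, $\rr^4\otimes\cc=\cc^2\oplus\cc^2$. So $n(L)=2$, and $v(\tau_L)=0$ by Proposition \ref{prop:twist}. Since $\kappa(5)=1$, Theorem \ref{thm:quoted} gives $\tau_L\in M_5$.
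\end{proof}

In particular, the twists along real Lagrangians could not have been used in place of the twists from Proposition \ref{prop:examples}.

\section{The remaining cases}
Three points are not settled here.

For the quartic we know $G_4$ only through its action on homology. Lemma \ref{lem:primitive} does not apply to the lens space of defect $8$, because $F_0$ has no second factor. The argument of Section \ref{sec:lines} does not apply either, because lines do not cover a quartic.

For the cubic we have $B_3\subset8\Lambda$, but we do not know whether $B_3=0$.

When $d\geq5$ is divisible by $3$ or $4$, we do not know whether $K_d\subset G_d$. This is the only ambiguity left in Theorem \ref{thm:flexible}.

\begin{thebibliography}{99}
\bibitem{ks} M. Kreck and Y. Su, Mapping class group of manifolds which look like complete intersections. We use its results as stated in \cite{rw}.
\end{thebibliography}

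\end{document}
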